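\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\Piv}{\mathrm{Piv}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Superlinearity of the critical chemical distance]{On superlinearity of the chemical distance in critical percolation in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider critical bond percolation on $\Z^d$ and the length of the shortest open path from the origin to Euclidean distance $n$. This length is known to be superlinear in the plane and in high dimensions. We prove that, for every $d\ge2$, it exceeds $n(\log n)^c$ outside an event of stretched exponential probability, and that travelling at any fixed positive speed has an exponential cost. As a consequence, the time constant of the supercritical chemical distance diverges as $p\downarrow p_c$, at least like a power of $\log\frac1{p-p_c}$. The proof rests on a folding inequality: a nearly straight open path can be bent by a lattice reflection at the price of a constant factor in probability.
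\end{abstract}

\maketitle

\section{Introduction and main results}

{\bf Bernoulli bond percolation}, which goes back to Broadbent and Hammersley \cite{BH}, is the random graph obtained by keeping each edge of $\Z^d$ independently with probability $p$. Once one knows which vertices are connected, the next question is how long the connections are. This is measured by the graph distance of the random graph, called the {\bf chemical distance}.

Above the critical parameter $p_c=p_c(d)$, the chemical distance is comparable to the Euclidean distance \cite{AP}. It satisfies a law of large numbers \cite{GM04} and exponential large deviation bounds \cite{GM07}. For $d\ge3$ and small deviations, Dembin and Nakajima \cite{DN} identified the upper tail rate function.

At $p_c$ the expected picture is different. Shortest paths should be fractal, of length about $n^{d_{\min}}$ at distance $n$, with a {\bf chemical distance exponent} $d_{\min}>1$. Rigorous results have been confined to the plane and to high dimensions. For $3\le d\le10$, the absence of an infinite critical cluster was obtained only recently \cite{OAI}, and we know of no superlinear bound in the literature. The aim of this paper is to prove such a bound in every dimension.

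\subsection{Chemical distance at and near criticality}
Let $d\ge2$. Under $\P_p$, the nearest-neighbour edges of $\Z^d$ are independently {\bf open} with probability $p$ and {\bf closed} otherwise. We write $\P:=\P_{p_c}$. Let $|\cdot|$ be the Euclidean norm and $B(x,r)$ the closed ball of $\R^d$. We denote by $\cD(x,y)\in[0,\infty]$ the least number of edges in an open path from $x$ to $y$, and set
\[\cD_n:=\min\{\cD(0,x):|x|\ge n\}.\]

\paragraph{\bf Time constant}
Garet and Marchand \cite{GM04} proved that for each $p>p_c$ there is a norm $\mu_p$ such that, for $x\in\Z^d$, almost surely $\cD(0,nx)/n\to\mu_p(x)$ along the integers $n$ with $0\leftrightarrow nx$. The unit ball of $\mu_p$ is the asymptotic shape. It shrinks as $p$ decreases, and it is natural to ask whether it shrinks to a point as $p\downarrow p_c$.

\medskip
\paragraph{\bf Straight crossings}
A {\bf $K$-crossing} is a self-avoiding path whose last vertex is its only vertex at distance at least $K$ from its first vertex. Any self-avoiding path $\gamma$ splits uniquely into successive $k$-crossings, called its {\bf $k$-pieces}, and a remainder that stays at distance less than $k$ from its own starting point. Let $\cN_k(\gamma)$ be the number of $k$-pieces. For integers $k\le K$ and $\delta>0$, define
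\[\mathcal S_\delta(k,K):=\left\{\begin{array}{c}\text{there is an open $K$-crossing $\gamma$ starting in $B(0,K)$}\\ \text{with }k\,\cN_k(\gamma)\le(1+\delta)K\end{array}\right\}.\]
This event puts no constraint on the path below the scale $k$.

\subsection{Main results}
Most of the work goes into the following estimate.

\begin{thm}[No straight crossings]\label{thm:straight}
Let $d\ge2$. There exist $\delta\in(0,1)$ and $C<\infty$ such that, for all large $k$ and all $K\ge k^C$,
\[\P(\mathcal S_\delta(k,K))\le K^{-1/3}.\]
\end{thm}

Applying it along a sequence of scales gives our main result.

\begin{thm}\label{thm:main}
Let $d\ge2$. There exists $C<\infty$ such that for all $p\le p_c$, $T\ge2$ and $n\ge1$,
\[\P_p(\cD_n\le Tn)\le3\exp\big(-n\,e^{-T^C}\big).\]
In particular, there exists $c>0$ such that for $n$ large enough,
\[\P_{p_c}\big(\cD_n\le n(\log n)^c\big)\le3e^{-\sqrt n}.\]
\end{thm}

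\begin{thm}[Divergence of the time constant]\label{thm:mu}
Let $d\ge2$. There exists $c>0$ such that for all $p\in(p_c,1]$ and $x\in\R^d$,
\[\mu_p(x)\ge c\,|x|\Big(\log\frac1{p-p_c}\Big)^{c}.\]
\end{thm}

\begin{rem}
Critical connection probabilities are bounded below by a power of the distance (Lemma~\ref{lem:connect}). Hence Theorem~\ref{thm:main} survives conditioning: given $0\leftrightarrow x$, we have $\cD(0,x)>|x|(\log|x|)^c$ with probability tending to one as $|x|\to\infty$.
\end{rem}

\begin{rem}
We do not prove the conjectured inequality $d_{\min}>1$. Joining two points at distance $k$ costs us a power of $k$. For this reason Theorem~\ref{thm:straight} gains one factor $1+\delta$ per range of scales $[k,k^C]$, and only of order $\log\log n$ such ranges fit below $n$.
\end{rem}

\subsection{The plane, high dimensions and the dimensions in between}
In the plane, Russo--Seymour--Welsh estimates show that a long thin rectangle is unlikely to be crossed at $p_c$. In high dimensions, the lace expansion shows that critical paths resemble random walks. Neither tool is available in between. Nor is the absence of an infinite critical cluster enough: directed models also die out at criticality \cite{BG}, although all their paths have linear length.

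Our substitute for crossing estimates concerns narrow cones. For a unit vector $v$ and $\vartheta\in(0,1)$, let
\[\cK(v,\vartheta):=\{x\in\R^d:\ |x-sv|\le\vartheta s\text{ for some }s\ge0\}.\]

\begin{thm}\label{thm:cone}
Let $d\ge2$. There exist $\vartheta>0$ and $C<\infty$ such that for every unit vector $v$, every $o\in\R^d$ and all $2\le r\le K$,
\[\P\big(B(o,r)\leftrightarrow\R^d\setminus B(o,K)\text{ in }o+\cK(v,\vartheta)\big)\le Cr^{2d+1}K^{-2/3}.\]
\end{thm}

\subsection{Link with first-passage percolation}
The chemical distance is the first passage time for weights equal to $1$ on open edges and to $\infty$ on closed edges. Replace $\infty$ by a finite number $H$, take $p=p_c$, and let $\mu^{H}$ be the time constant of this first-passage model.

\begin{cor}\label{cor:fpp}
Let $d\ge2$. There exists $c>0$ such that $\mu^H(x)\ge c|x|(\log H)^c$ for all $H\ge2$ and $x\in\R^d$.
\end{cor}

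\subsection{Related work}
\subsubsection{Critical chemical distance}
For $d=2$, Aizenman and Burchard \cite{AB} proved a lower bound $n^{1+c}$. Our passage from Theorem~\ref{thm:straight} to Theorem~\ref{thm:main} follows their idea that a path which is rarely straight must be long. Damron, Hanson and Sosoe \cite{DHS} showed that the shortest crossing of a square is shorter than the lowest one by a power of $n$. For $d\ge11$, where the lace expansion applies \cite{FH}, the chemical distance is of order $n^2$; see \cite{KN,CHS}, and \cite{BRH} for scaling limits. In these dimensions the known bounds are stronger than ours.

\subsubsection{Dependence of the time constant on $p$}
Cerf and Dembin \cite{CD} proved that $p\mapsto\mu_p$ is Lipschitz away from $p_c$; see also Can, Nakajima and Nguyen \cite{CNN}. The regime $p\downarrow p_c$ is studied in high dimensions by Gu, Hutchcroft and Li \cite{GHL}.

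\subsubsection{Surgery at cut-points}
Our starting point is the surgery of Dembin and Nakajima \cite{DN}, who move half-spaces and quadrants of the configuration and repair the geodesic near a cut-point. A loss of $e^{o(n)}$ is harmless for their purpose, whereas we can afford only a constant factor.

Duminil-Copin and Hammond \cite{DCH} proved that self-avoiding walk is sub-ballistic by applying lattice symmetries at renewal and cone points. Cone points are also central to Ornstein--Zernike theory \cite{CI}. Percolation presents a difficulty that is absent for a single walk: the modified configuration may contain many bent paths, so the place of the surgery cannot be read from it. We resolve this by counting pivotal sets, in the spirit of Aizenman and Grimmett \cite{AG}, at all scales at once. The proof of Theorem~\ref{thm:cone} is a dynamic renormalization in the tradition of \cite{BGN,BG}, with paths in the role of seeds.

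\subsection{Sketch of the proofs}
\subsubsection{Sketch of the proof of Theorem~\ref{thm:cone}}
Explore a cluster hyperplane by hyperplane. Each time it reaches a new hyperplane, it has a fresh chance to start an arm in a narrow cone. If the arm probability decays with an exponent smaller than $1$, a second moment computation shows that a long path starts an equally long arm in a reflected direction with high probability. The new arm does the same, and one obtains an infinite cluster at some $p<p_c$.

\subsubsection{Sketch of the proof of Theorem~\ref{thm:straight}}
We turn a straight crossing into an arm in a narrow cone, losing only a factor $K^{1/4}$. A union bound over the endpoint would lose far more. Instead, we steer the path towards a prescribed point, one scale at a time.

Over a short stretch, the position of a straight path is essentially predictable from the part of the configuration that it has already crossed (Lemma~\ref{lem:select}). Two reflections in parallel hyperplanes shift the rest of the path, so a bounded number of reflections corrects its position. Each reflection costs a constant factor (Lemma~\ref{lem:fold}). Indeed, either the bent connection does not need the exact place of the fold, or a ball around the fold is pivotal and the place can be recovered at that precision.

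\subsection{Notation and terminology}
Constants $c,C$, and those implicit in $O(\cdot)$, depend only on $d$. An edge lies in a set if both its endpoints do. Paths need not be self-avoiding unless this is stated. We use the Harris and BK inequalities as in \cite[Chapter 2]{Gri}.

\medskip\noindent\textit{Mirrors.}
By symmetry, we only consider {\bf ordered} unit vectors $v$, that is, with $v_1\ge\dots\ge v_d\ge0$. For $2\le l\le d$, set
\[(\nu_l,\tau_l):=\begin{cases}(\mathbf e_l,\mathbf e_1)&\text{if }v_l\ge v_1/2,\\(\mathbf e_1-\mathbf e_l,\mathbf e_1+\mathbf e_l)&\text{otherwise,}\end{cases}\]
and let $(\nu_1,\tau_1):=(\tau_2,\nu_2)$. Then $\nu_1,\dots,\nu_d$ is a basis of $\R^d$. With $\alpha:=1/(20\sqrt d)$,
\begin{equation}\label{eq:angles}
\nu_l\cdot\tau_l=0,\qquad\nu_l\cdot v\ge10\alpha,\qquad\tau_l\cdot v\ge10\alpha.
\end{equation}
Let $R_l$ be the linear reflection with normal $\nu_l$. For $h\in\Z$, the reflection in $\{x:\nu_l\cdot x=h\}$ is an automorphism of the lattice.

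\medskip\noindent\textit{Cones.}
We always take $\vartheta\le\alpha$ and write $\cK:=\cK(v,\vartheta)$. This cone is stable under addition. By \eqref{eq:angles}, $\tau_l\cdot x\ge\alpha|x|$ for $x\in\cK$.

\subsection{Organisation of the paper}
Section~\ref{sec:renorm} contains the proof of Theorem~\ref{thm:cone}. In Section~\ref{sec:fold}, we establish the folding inequality, and in Section~\ref{sec:straight} we use it to prove Theorem~\ref{thm:straight}. The bounds on distances are derived in Section~\ref{sec:distance}. Two elementary lemmas are proved in the appendix.

\section{Renormalization}\label{sec:renorm}

\subsection{Preliminaries on critical percolation}
For every finite set $S\ni0$, one has (see \cite{DCT})
\begin{equation}\label{eq:phi}
p_c\sum_{x\in S,\ y\notin S,\ |x-y|=1}\P(0\leftrightarrow x\text{ in }S)\ge1.
\end{equation}
The next lemma is a known consequence; the argument is that of Cerf \cite{Cerf}.

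\begin{lem}\label{lem:connect}
There exists an integer $C_0$ such that the following hold.
\begin{enumerate}
\item For $\tau\in\{\mathbf e_1,\mathbf e_1+\mathbf e_2\}$ and each integer $m\ge1$, there is $x\in\Z^d$ with $\tau\cdot x=m$ and
\[\P\big(0\leftrightarrow x\text{ in }\{y\in B(0,C_0m):\tau\cdot y\ge0\}\big)\ge m^{-d}/C_0.\]
\item For $r\ge2$ and vertices $x,y\in B(z,r)$, we have $\P(x\leftrightarrow y\text{ in }B(z,C_0r))\ge r^{-C_0}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $S\subset[-m,m]^d$ be the set of vertices $y$ such that $\tau\cdot gy\le m$ for every signed permutation $g$. By \eqref{eq:phi} and symmetry, some $x\in S$ with $\tau\cdot x=m$ satisfies $\P(0\leftrightarrow x\text{ in }S)\ge cm^{-d}$. Applying the map $y\mapsto x-y$ gives (1).

For $\tau=\mathbf e_1$, the reflection in $\{y_1=m\}$ fixes $x$ and sends $0$ to $2m\mathbf e_1$. By the Harris inequality, $\P(0\leftrightarrow2m\mathbf e_1\text{ in }B(0,Cm))\ge cm^{-2d}$. Concatenating at most $d$ such connections and $d$ single edges gives (2).
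\end{proof}

\subsection{Arms started from a path}
Fix an ordered $v$ and write $(\nu,\tau,R):=(\nu_2,\tau_2,R_2)$. We call $\tau\cdot x$ the {\bf level} of $x$. It changes by at most one along an edge. For $r\ge2$ and integers $m\ge0$, define
\[\cW:=\{x\in\cK+B(0,r):\tau\cdot x\ge0\},\qquad q_p(m):=\P_p(0\leftrightarrow\{\tau\cdot x=m\}\text{ in }\cW).\]

\begin{prop}\label{prop:arm}
If $\vartheta=\vartheta(d)$ is small enough, then $q_{p_c}(m)\le\big(\frac r{\vartheta m}\big)^{2/3}$ for all $m\ge1$.
\end{prop}

\begin{proof}
Let $m_*$ maximize $s^{2/3}q_{p_c}(s)$ over $s\in\{1,\dots,m\}$. It suffices to show that $m_*<r/\vartheta$, so suppose the contrary. Each $q_p(s)$ is a polynomial in $p$, and $q_{p_c}(1)\ge p_c$. Hence there is $p<p_c$ such that $q:=q_p(m_*)$ satisfies
\begin{equation}\label{eq:regular}
q_p(s)\le2(m_*/s)^{2/3}q\quad(1\le s\le m_*),\qquad m_*q\ge c\,\vartheta^{-1/3}.
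\end{equation}
We will construct an infinite cluster under $\P_p$, which is a contradiction.

Let $X,Y$ be the linear combinations of $\tau\cdot x$ and $\nu\cdot x$ such that $X+Y$ is the level and $Y(v)=X(Rv)=0$. They are exchanged by $R$, and their norms are bounded by \eqref{eq:angles}. Set $U:=m_*/3$. An {\bf $X$-arm} from $z$ is an open path in $z+\cW$ that starts at $z$ and stops on reaching level $\tau\cdot z+m_*$. Along it, $Y$ stays within $\eta U$ of $Y(z)$, where $\eta:=C\vartheta$. We may assume that $\eta U\ge1$ and $\eta\le1/40$. A {\bf $Y$-arm} is defined in the same way with $R\cW$.

\medskip\noindent{\bf Step 1: tests.}
Let $\mathbf E_t$ be the set of edges having an endpoint of level less than $t$, and $\cF_t$ the $\sigma$-field generated by their states. Arms from a vertex of level $t$ are independent of $\cF_t$. Fix a deterministic path $\Gamma$ in $\cW$ that starts at $0$ and stops on reaching level $m_*$. To each {\bf node} $(i,j)\in\N^2$, attach $t_{ij}:=\lfloor(i+j-\frac12)U\rfloor$ and the sets
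\begin{align*}
\Pi_{ij}&:=\{|X-iU|\le4U,\ |Y-jU|\le4U\},\\
V_{ij}&:=\{|X-iU|\le U/8,\ |Y-jU|\le U/4\}.
\end{align*}
A vertex of level $t$ is a {\bf pioneer} of $(i,j)$ if it is joined to $\Gamma$ by an open path, possibly empty, whose edges all belong to $\mathbf E_t$, and whose edges outside $\mathbf E_{t_{ij}}$ lie in $\Pi_{ij}$.

The {\bf $Y$-test} of $(i,j)$ runs as follows. Divide $V_{ij}$ into bins according to the value of $\lfloor X/(\eta U)\rfloor$, and go through the levels in increasing order. At level $t$, if some pioneer lies in a bin that is not full, select one such pioneer $z_t$ by a fixed rule and call it a {\bf trial}. A bin becomes full when it contains $\lceil\eta U\rceil$ trials. The test fails if there are at least $U/30$ trials and no $Y$-arm starts from any of them.

The $X$-test is defined by exchanging $(X,i)$ and $(Y,j)$. The node is {\bf bad} if one of its tests fails, and {\bf good} otherwise.

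\medskip\noindent{\bf Step 2: bad nodes are rare.}
In the $Y$-test, let $\xi_t$ be the indicator that a $Y$-arm starts from $z_t$. Let $\Lambda_t$ be the largest $s\le m_*$ such that $z_t$ is connected to level $t+s$ in $z_t+R\cW$. Set $\Delta:=\sum_t(\xi_t-q)$, where the sum is over the trials. There are at most $U$ of them.

Consider trials at levels $t\le t'$ and condition on $\cF_{t'}$. If $|X(z_t)-X(z_{t'})|>2\eta U$, the two arms use disjoint sets of edges, so $(\xi_t-q)(\xi_{t'}-q)$ has conditional mean zero. Otherwise its conditional mean is at most $q\,\mathbf 1\{\Lambda_t\ge t'-t\}$, because this indicator is $\cF_{t'}$-measurable and dominates $\xi_t$. For each $t$, the second case concerns at most five bins, hence at most $10\eta U$ values of $t'$. Using \eqref{eq:regular}, we get
\begin{align*}
\E_p[\Delta^2\mid\cF_{t_{ij}}]&\le2q\,\E_p\Big[\sum_t\min(\Lambda_t+1,10\eta U)\Bigm|\cF_{t_{ij}}\Big]\\
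&\le2qU\sum_{0\le s\le10\eta U}q_p(s)\le C\vartheta^{1/3}(Uq)^2.
\end{align*}
A failure forces $|\Delta|\ge Uq/30$. Thus, given $\cF_{t_{ij}}$, the node is bad with probability at most $C\vartheta^{1/3}$.

Whether $(i,j)$ is bad is determined by $\cF_{t_{ij}}$ and the edges of $\Pi_{ij}$. Among nodes that are congruent modulo $10$, those with the same $i+j$ have disjoint sets $\Pi_{ij}$, and the edges of these sets belong to $\mathbf E_{t_{i'j'}}$ whenever $i'+j'>i+j$. By successive conditioning, any $s$ given nodes are all bad with probability at most $(C\vartheta^{1/3})^{s/100}$.

\medskip\noindent{\bf Step 3: good nodes pass arms on.}
Say that a node {\bf emits} an $X$-arm if one starts from a trial of its $X$-test, and similarly for $Y$-arms. By convention, $(0,0)$ emits $\Gamma$.

Suppose that $(i,j)$ emits an $X$-arm from $z$, and let $i'\in\{i+1,i+2\}$. There are at least $U/6$ integers $t$ with $|t-Y(z)-i'U|\le U/10$. For each of them, the first vertex of the arm at level $t$ lies in $V_{i'j}$. It is a pioneer of $(i',j)$, since $\tau\cdot z\le t_{i'j}$ and the arm lies in $\Pi_{i'j}$. If the $Y$-test of $(i',j)$ makes no trial at level $t$, then this vertex lies in a full bin. A full bin accounts for at most $4\eta U$ such levels and contains at least $\eta U$ trials. Hence there are at least $U/30$ trials, and $(i',j)$ emits a $Y$-arm if it is good.

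The symmetric statement holds for $Y$-arms. Consequently, if $(i,j)$ emits an $X$-arm and all nodes of $(i,j)+\{0,1,2\}^2$ are good, then $(i+1,j+2)$ and $(i+2,j+1)$ emit $X$-arms. This defines an oriented site percolation with steps $(1,2)$ and $(2,1)$. By Step 2, any $s$ given sites are all closed with probability at most $\varepsilon^s$, where $\varepsilon\to0$ as $\vartheta\to0$. For small $\vartheta$, the contour argument \cite[Section 10]{Dur} yields an infinite oriented path from the origin with positive probability. On this event, infinitely many vertices are connected to the finite set $\Gamma$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:cone}}
We may assume that $v$ is ordered and that $K$ is large. Let $P$ be the probability in the statement. Some vertex $y\in B(o,r)$ is the start of the required path with probability at least $cr^{-d}P$. Take $x$ from Lemma~\ref{lem:connect}(1) with $m=\lceil2r\rceil$, and translate this event by $x-y$. The translated cone has its apex in $B(0,Cr)$ at a nonnegative level, and the translated path reaches level $\lfloor cK\rfloor$. By the Harris inequality and Proposition~\ref{prop:arm} with $Cr$ in place of $r$,
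\[cr^{-2d}P\le q_{p_c}(\lfloor cK\rfloor)\le C(r/K)^{2/3}.\]
This proves the theorem.\qed

From now on $\vartheta$ is fixed.

\section{Folding at cone points}\label{sec:fold}

Let $(\nu,\tau)=(\pm\nu_l,\tau_l)$ for some $l$. For $z\in\Z^d$, let $\sigma_z$ be the reflection in the hyperplane through $z$ with normal $\nu$. Let $w$ be a power of two and $Z\subset\Z^d$ a translate of $\{1,\dots,w\}^d$. For $z\in Z$, define
\[\cU^\pm(z):=\left\{x\in\R^d:\begin{array}{l}\pm\tau\cdot(x-z)\ge\alpha|x-z|,\text{ and}\\ \pm\nu\cdot(x-z)\ge\alpha|x-z|\text{ if }|x-z|\le C_1w\end{array}\right\},\]
where $C_1=C_1(d)$ is a large constant fixed in the proof below. Set $C_2:=3d+C_0$.

In the next lemma, one should think of $A(z,x)$ as the existence of a path arriving at $x$, and of $F(z,y)$ as the existence of a path leaving from $y$.

\begin{lem}[Folding inequality]\label{lem:fold}
Let $r\ge2$ and $w\ge r^{C_2}$. For $z\in Z$ and vertices $x,y\in B(z,r)$, let $A(z,x)$ and $F(z,y)$ be increasing events determined by the edges in $\cU^-(z)$ and in $\cU^+(z)$ respectively. For $h\in\Z$, set
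\begin{align*}
S_h&:=\bigcup_{z\in Z:\ \nu\cdot z=h}\ \bigcup_{x,y}A(z,x)\cap F(z,y),\\
E&:=\bigcup_{z\in Z}\ \bigcup_{x,y}A(z,x)\cap\sigma_zF(z,y)\cap\{x\leftrightarrow\sigma_zy\text{ in }B(z,C_0r)\}.
\end{align*}
Then $\sum_h\P(S_h)\le Cw\,\P(E)$.
\end{lem}

\begin{proof}
Call $z$ a {\bf corner} if the corresponding event in the definition of $E$ occurs. Let $E_h$ be the increasing event that there is a corner $z$ with $\nu\cdot z\le h$. For a ball $B$, let $\Piv_h(B)$ be the event that $E_h$ occurs, and no longer occurs once all edges in $B$ are closed.

\medskip\noindent{\bf Step 1: two independent configurations.}
Let $z,z'\in Z$ satisfy $\nu\cdot z=\nu\cdot z'=h$, and let $x\in\cU^-(z)\cap\cU^+(z')$. The conditions on $\tau$ give $\alpha(|x-z|+|x-z'|)\le\tau\cdot(z-z')\le Cw$. For $C_1$ large, the conditions on $\nu$ therefore apply, and they force $x=z=z'$.

Hence the family of events $A$ and the family of events $F$ appearing in $S_h$ are independent. Moreover, $\sigma_z$ is the same map for all these $z$. If $\omega^-,\omega^+$ are independent configurations of law $\P$, it follows that $\P(S_h)$ is the probability that
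\begin{equation}\label{eq:twocopy}
\omega^-\in A(z,x)\text{ and }\omega^+\in\sigma_zF(z,y)\quad\text{for some $z,x,y$ with }\nu\cdot z=h.
\end{equation}

\medskip\noindent{\bf Step 2: merging them scale by scale.}
For each dyadic subcube $Q$ of $Z$, of side $s$, fix $z_Q\in Q$ and let $B_Q:=B(z_Q,10\sqrt d\,s/\alpha)$. Write $\hat Q$ for the parent of $Q$. We take $C_1$ so large that, for every $z\in Z$, the ball $B(z,C_1w)$ contains all the balls $B_Q$ and $B(z',C_0r)$, $z'\in Z$.

The {\bf splice at $Q$} is the configuration equal to $\omega^-$ on the edges whose midpoint $x$ satisfies $\tau\cdot(x-z_Q)<0$, and to $\omega^+$ on the other edges. Let $\omega_Z$ be the splice at $Z$. Inductively, let $\omega_Q$ be equal to the splice at $Q$ on the edges in $B_{\hat Q}$, and to $\omega_{\hat Q}$ elsewhere. Each $\omega_Q$ has law $\P$.

Let $z\in Q$. On edges not in $B_Q$, the splice at $Q$ agrees with $\omega^-$ in $\cU^-(z)$ and with $\omega^+$ in $\sigma_z\cU^+(z)$. This follows from the conditions on $\tau$, which $\sigma_z$ preserves. By induction the same is true of $\omega_Q$. When $Q=\{z\}$, no exception is needed for the edges in $B_Q$.

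So if \eqref{eq:twocopy} holds, then $\omega_{\{z\}}\in A(z,x)\cap\sigma_zF(z,y)$. Follow the cubes from $Z$ down to $\{z\}$, and consider the first one, if any, for which $\omega_Q\in E_h$. If $Q\ne Z$, then $\omega_Q\in\Piv_h(B_{\hat Q})$, because $\omega_Q$ and $\omega_{\hat Q}$ agree outside $B_{\hat Q}$. Therefore
\begin{equation}\label{eq:chain}
\P(S_h)\le\P(E)+\sum_Q\P(\Piv_h(B_{\hat Q}))+\sum_{z,x,y}\P\big((A(z,x)\cap\sigma_zF(z,y))\setminus E_h\big).
\end{equation}
The sums are over the cubes $Q\ne Z$ that meet $\{\nu\cdot z=h\}$, and over the triples with $\nu\cdot z=h$.

To bound a term of the last sum, let $N$ be the event that $E_h$ fails once $B(z,C_0r)$ is closed. It contains the complement of $E_h$ and depends only on the edges outside this ball. Condition on those edges, and apply the Harris inequality and Lemma~\ref{lem:connect}(2) inside the ball. We obtain
\begin{equation}\label{eq:gap}
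\P\big(A(z,x)\cap\sigma_zF(z,y)\cap N\big)\le r^{C_0}\,\P\big(\Piv_h(B(z,C_0r))\big).
\end{equation}

\medskip\noindent{\bf Step 3: counting pivotal balls.}
Fix a configuration in $E$ and a corner $z^*$ for which $\nu\cdot z^*$ is minimal. Suppose that $\Piv_h(B)$ occurs, where $B$ is one of the balls above and $B\subset B(z,\rho)$ with $\nu\cdot z=h$. Then $h\ge\nu\cdot z^*$, so closing $B$ must destroy the corner $z^*$. Hence $B$ contains a point $x$ of $B(z^*,C_0r)$ or of $\cU^-(z^*)\cup\sigma_{z^*}\cU^+(z^*)$. In the second case,
\[\alpha|x-z^*|\le\nu\cdot(z^*-x)\le\nu\cdot(z-x)\le2\rho.\]
In both cases $|z-z^*|\le C(\rho+r)$.

It follows that at most $Cs(1+r/s)^d$ pairs $(h,Q)$ with $Q$ of side $s$ contribute to \eqref{eq:chain} in this configuration. Their total number over dyadic $s\le w$ is at most $C(w+r^d)$. Likewise, at most $Cr^{3d}$ triples $(z,x,y)$ contribute through \eqref{eq:gap}. Summing \eqref{eq:chain} over the $O(w)$ relevant values of $h$ gives
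\[\sum_h\P(S_h)\le C(w+r^{3d+C_0})\,\P(E)\le Cw\,\P(E).\qedhere\]
\end{proof}

\section{Straight crossings (Theorem~\ref{thm:straight})}\label{sec:straight}

We will use the following two lemmas, whose proofs are given in the appendix.

\begin{lem}\label{lem:maximal}
Let $a_1,\dots,a_N\ge0$ and $\lambda>0$. At most $4\lambda^{-1}\sum_la_l$ integers belong to an interval $[i,j]$, with integers $0\le i<j\le N$, such that $a_{i+1}+\dots+a_j>\lambda(j-i)$.
\end{lem}

\begin{lem}\label{lem:select}
Let $(\cF_i)_{0\le i\le J}$ be a filtration and $\mathcal A$ a finite set. Let $G_{i,a}\in\cF_{i+1}$ for $0\le i<J$ and $a\in\mathcal A$. For $m\ge1$, the probability that, for some $a$, at least $m$ of the events $G_{0,a},\dots,G_{J-1,a}$ occur is at most
\[(J+2^J)\,|\mathcal A|^{1/m}\max_i\E\Big[\max_a\P(G_{i,a}\mid\cF_i)\Big].\]
\end{lem}

\subsection{Chains and blocks}
Fix an ordered $v$. Set $m_0:=10d$ and $J:=2^{10d+1}m_0$. We will choose an integer $M$ large in terms of $d$, and then take $k$ large. Until $M$ is fixed in Section~\ref{sec:proofstraight}, and throughout Section~\ref{sec:steer}, constants do not depend on $M$. For $j\ge0$, set
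\[N_j:=k^{C_2}M^j,\qquad L_j:=kN_j,\qquad w_j:=L_j/M^2.\]
Thus $w_{j+1}=Mw_j=L_j/M$.

A {\bf chain} with $N$ steps is a path with marked vertices $x_0,\dots,x_N$, in this order and including its endpoints, such that the part between $x_i$ and $x_{i+1}$ lies in $B(x_i,2k)$. Its {\bf deviation} is $\sum_i|x_{i+1}-x_i-kv|$.

We define {\bf blocks} and their {\bf weights} recursively.
\begin{itemize}
\item[-] A $0$-block is a single vertex. It has weight $1$.
\item[-] A $(j+1)$-block is a chain with $2JN_j$ steps. For $0\le i<J$, its $i$-th child is the $j$-block starting at its mark of index $(2i+1)N_j$. Its weight is $0$ if its deviation exceeds $2Jw_j$. Otherwise its weight is the mean of the weights of its $J$ children.
\end{itemize}
A $j$-block lies within distance $O(w_{j+1})$ of its first vertex. At stage $j$, an {\bf $(N,t)$-run} is a chain with $N$ steps and deviation at most $2Jw_j$, followed by a $j$-block of weight at least $t$.

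Fix a ball $B_0$, the source. For $b\in\R^d$, consider the backward cone
\[\cR_j(b):=b+\sqrt M\,w_jv-\cK.\]
With a constant $C_3$ given by the next lemma, and for $t>0$, define two events.
\begin{itemize}
\item[-] $E_j(b,t)$: there is an open path in $\cR_j(b)$ from $B_0$ to a vertex of $B(b,C_3w_j)$, at which an open $j$-block of weight at least $t$ starts.
\item[-] $G_j(b,a,t)$: there is an open path in $\cR_{j+1}(b)$ from $B_0$ to a vertex of $B(b+a,3Jw_j)$, at which an open $(N_j,t)$-run starts.
\end{itemize}

The next lemma says that the offset $a$ can be removed at bounded cost. Its proof is postponed to Section~\ref{sec:steer}.

\begin{lem}[Steering]\label{lem:steer}
There exist $C_3,c>0$ such that the following holds for $M$ and then $k$ large enough. For all $j\ge0$ and $b\in\R^d$, there is a point $b'=b+L_jv+O(w_{j+1})$ such that, for all $t>0$ and $|a|\le C_3w_{j+1}$,
\[\P(E_j(b',t)\mid\cF)\ge c\,\P(G_j(b,a,t)\mid\cF),\]
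where $\cF$ is generated by the edges in $\cR_{j+1}(b)$.
\end{lem}

\subsection{From one scale to the next}

\begin{prop}\label{prop:descent}
Let $M$ and then $k$ be large enough. For all $j\ge0$, $b\in\R^d$ and $t>0$, there exist $t'>0$ and $b'$ with $v\cdot(b'-b)\ge L_j/2$ such that
\[t^\kappa\,\P(E_{j+1}(b,t))\le M^{1/4}\,(t')^\kappa\,\P(E_j(b',t')),\qquad\text{where }2^\kappa=M^{1/10}.\]
\end{prop}

\begin{proof}
Let $\mathcal A$ be a $w_j$-net of $B(0,C_3w_{j+1})$ with $|\mathcal A|\le CM^d$. Set $b_i:=b+2iL_jv$, and let $\cF_i$ be generated by the edges in $\cR_{j+1}(b_i)$. These cones increase with $i$. For $M$ large, $\cR_{j+1}(b_i)$ contains every point at distance $O(w_{j+1})$ from the segment $[b,b_i]$. In particular, $G_j(b_i,a,t')\in\cF_{i+1}$ for all $a\in\mathcal A$ and $t'>0$.

Suppose that $E_{j+1}(b,t)$ occurs, and choose $a\in\mathcal A$ such that the block starts within $w_j$ of $b+a$. Its deviation is at most $2Jw_j$. Hence its mark of index $2iN_j$ lies in $B(b_i+a,3Jw_j)$, and the path from $B_0$ to this mark lies in $\cR_{j+1}(b_i)$. So $G_j(b_i,a,t')$ occurs whenever the $i$-th child has weight at least $t'$.

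The mean weight of the children is at least $t$. Thus either $m_0$ of them have weight at least $t/2$, or one of them has weight at least $Jt/(2m_0)=2^{10d}t$. Apply Lemma~\ref{lem:select} with $m=m_0$ in the first case and $m=1$ in the second. Let $b_i'$ be the point that Lemma~\ref{lem:steer} associates with $b_i$. Since it does not depend on $a$, we get
\[\P(E_{j+1}(b,t))\le CM^{1/10}\max_i\P(E_j(b_i',t/2))+CM^d\max_i\P(E_j(b_i',2^{10d}t)).\]
Now $t^\kappa=M^{1/10}(t/2)^\kappa=M^{-d}(2^{10d}t)^\kappa$. This gives the claim with the factor $CM^{1/5}$, which is at most $M^{1/4}$ for $M$ large.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:straight}}\label{sec:proofstraight}
Fix $M=M(d)$ large, and define $\delta$ by $\sqrt\delta=1/(48M^2)$. Let $j$ be maximal such that a $j$-block has at most $K/(4k)$ steps. If $K\ge k^C$ with $C$ large, then $j\ge1$, $cK\le L_{j-1}\le K$ and $M^j\le K$.

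On $\mathcal S_\delta(k,K)$, the $k$-pieces of the crossing form an open chain with marks $x_0,\dots,x_N$. Here $K/(2k)\le N\le(1+\delta)K/k$ and $|x_N-x_0|\ge K-k$. If $u$ is the unit vector in the direction of $x_N-x_0$, then for $k$ large,
\[\sum_i|x_{i+1}-x_i-ku|^2\le N(k+1)^2+Nk^2-2k(K-k)\le3\delta Nk^2.\]
By the Cauchy--Schwarz inequality, the deviation is at most $3\sqrt\delta Nk$ with respect to some $v$ in a fixed $\sqrt\delta$-net of the sphere. At the cost of a constant factor we fix $v$, and by symmetry we take it ordered.

Call a mark {\bf calm} if every sub-chain containing it has deviation at most $k/M^2$ times its number of steps. By Lemma~\ref{lem:maximal}, at most $N/4$ marks are not calm. The weight of a $j$-block inside the chain is at least the proportion of calm marks among the $J^j$ $0$-blocks descending from it. There are at least $N/2$ possible positions for the block. Averaging over them, we find one of weight at least $1/2$.

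This block starts in $B(0,3K)$, which is covered by a bounded number of balls $B(b,C_3w_j)$. Each of these is contained in the corresponding cone $\cR_j(b)$. Hence, taking a suitable one as $B_0$,
\[\P(\mathcal S_\delta(k,K))\le C\,\P(E_j(b,1/2)).\]

Apply Proposition~\ref{prop:descent} $j$ times. Since $E_0(b',t')$ is empty for $t'>1$, we obtain
\[\P(E_j(b,1/2))\le CK^{1/4}\,\P(E_0(b',t'))\]
for some $t'$ and some $b'$ with $v\cdot(b'-b)\ge L_{j-1}/2$. On $E_0(b',t')$, an open path in the cone $\cR_0(b')$ joins a point within $L_0$ of its apex to $B_0$. The ball $B_0$ is at distance more than $L_{j-1}/4$ from the apex. By Theorem~\ref{thm:cone},
\[\P(\mathcal S_\delta(k,K))\le CL_0^{2d+1}K^{1/4-2/3}.\]
Since $L_0=k^{C_2+1}$, this is at most $K^{-1/3}$ when $K\ge k^C$ with $C$ large.\qed

\subsection{Proof of Lemma~\ref{lem:steer}}\label{sec:steer}
Write $\cR:=\cR_{j+1}(b)$ and fix the states of its edges. All probabilities below refer to the remaining edges.

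\medskip\noindent{\bf Step 1: the route.}
By \eqref{eq:angles}, the vectors $R_lv-v$, $1\le l\le d$, form a basis whose matrix has a bounded inverse. Set $a_*:=C'w_{j+1}\sum_l(R_lv-v)$ and $b':=b+a_*+L_jv$. If $C'$ is large in terms of $C_3$, there are multiples $\lambda_1,\dots,\lambda_d$ of $k$ in $[w_{j+1},2C'w_{j+1}]$ such that
\[a+\sum_l\lambda_l(R_lv-v)=a_*+O(k).\]

Let $u_{2l-1}$ be a multiple of $k$ nearest to $lL_j/(d+1)$, and let $u_{2l}:=u_{2l-1}+\lambda_l$. Let $\beta:[0,L_j]\to\R^d$ start at $b+a$ and have velocity $R_lv$ on $[u_{2l-1},u_{2l}]$ and $v$ elsewhere. Then $\beta(L_j)=b'+O(k)$.

Set $s_0:=0$ and $s_{2d}:=L_j$. For $0<i<2d$, let $s_i$ be a multiple of $k$ nearest to $(u_i+u_{i+1})/2$. Let $g_i:=R_l$ if $i=2l-1$, and let $g_i$ be the identity if $i$ is even.

Set $\rho_i:=3JC_4^{\,i}w_j$, where $C_4$ is chosen in Step 2. For $0\le i\le2d$, let $H_i$ be the event that there exist:
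\begin{itemize}
\item[-] an open path from $B_0$ to a vertex of $B(\beta(s_i),\rho_i)$, each of whose vertices is in $\cR$ or within $\rho_i$ of $\beta([0,s_i])$;
\item[-] an open path starting at that vertex which is the image under $g_i$ of an $((L_j-s_i)/k,t)$-run.
\end{itemize}
The constant $C_4$ will not depend on $C_3$ or $C'$, so we may set $C_3:=3JC_4^{2d}+1$.

Clearly $G_j(b,a,t)\subset H_0$. We also have $H_{2d}\subset E_j(b',t)$ for $M$ large. Indeed, let $o$ be the apex of $\cR_j(b')$, and let $x$ be within $\rho_{2d}$ of $\beta(s)$. If $s\ge u_{2d}$, then $o-x=(L_j-s+\sqrt Mw_j)v+O(w_j)$. If $s<u_{2d}$, then $o-x=(L_j-s)v+O(L_j/M)$ and $L_j-s\ge cL_j$. In both cases $o-x\in\cK$. The same holds when $x$ is the apex of $\cR$, so $\cR\subset\cR_j(b')$.

It therefore suffices to prove that $\P(H_{i+1})\ge c\,\P(H_i)$ for $0\le i<2d$.

\medskip\noindent{\bf Step 2: one fold.}
Write $\rho:=\rho_i$, $u:=u_{i+1}$ and $\bar v:=g_iv$. Let $l$ be such that $g_{i+1}=R_lg_i$. Take $\tau:=\tau_l$, and $\nu:=\pm\nu_l$ with the sign for which $\nu\cdot\bar v>0$. Then $\nu\cdot\bar v\ge10\alpha$ and $\tau\cdot\bar v\ge10\alpha$.

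Set $\rho':=10\rho/\alpha$ and $r:=10k/\alpha$. Let $Z$ be a cube whose side $w\in[2\rho',4\rho']$ is a power of two, and which contains the vertices of $B(\beta(u),\rho'/2)$. For $k$ large, $w\ge w_0\ge r^{C_2}$. We apply Lemma~\ref{lem:fold} to the following events.
\begin{itemize}
\item[-] $A(z,x)$: there is an open path in $\cU^-(z)$ from $B_0$ to $x$, each of whose vertices is in $\cR$ or within $\rho'$ of $\beta([0,u])$.
\item[-] $F(z,y)$: there is an open path in $\cU^+(z)$ that starts at $y$ and consists of two parts. The first stays within $\rho'$ of the segment $z+[0,s_{i+1}-u]\bar v$ and ends within $\rho'$ of its far end. The second is the image under $g_i$ of an $((L_j-s_{i+1})/k,t)$-run.
\end{itemize}
For $z\in Z$ and $\xi\in\cR$, we have $z-\xi\in\cK$ and $\tau\cdot(z-\xi)\ge cL_j$. Thus the edges of $\cR$ enter only through the events $A(z,x)$, and the lemma applies with their states fixed.

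Since $|z-\beta(u)|\le\sqrt d\,w$, the event $E$ of the lemma is contained in $H_{i+1}$ if $C_4:=50\sqrt d/\alpha$. It remains to show that on $H_i$, the event $S_h$ occurs for at least $cw$ values of $h$. Lemma~\ref{lem:fold} then gives $cw\,\P(H_i)\le Cw\,\P(H_{i+1})$.

\medskip\noindent{\bf Step 3: there are many cone points.}
Take paths realizing $H_i$, and consider the chain that opens the run. Index its marks by the times $s_i,s_i+k,\dots,L_j$. Its deviation from the direction $\bar v$ is at most $\rho$. In particular, the step starting at time $s$ is within $3\rho$ of $\beta(s_i)+(s-s_i)\bar v$.

Call a mark {\bf regular} if every sub-chain containing it has deviation at most $\alpha k$ times its number of steps. By Lemma~\ref{lem:maximal}, at most $4\rho/(\alpha k)$ marks are not regular. So at least $\rho/k$ regular marks have their time within $4\rho/\alpha$ of $u$. These times lie well inside $(s_i,s_{i+1})$, because $\rho=O(w_{j+1}/M)$.

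The values of $\nu\cdot x$ at two regular marks differ by at least $\alpha k$. The vertices within distance $k$ of a mark realize every integer within $k$ of its value. Hence the vertices $z$ within distance $k$ of these marks, which all belong to $Z$, realize at least $cw$ values of $\nu\cdot z$.

Fix such a $z$. Let $x$ and $y$ be the marks $\lceil3/\alpha\rceil$ steps before and after the corresponding regular mark. They belong to $B(z,r)$. By regularity, each vertex $\xi$ of the chain after $y$ satisfies $|\xi-z-s\bar v|\le2\alpha s$ for some $s>0$. Each vertex of the chain before $x$ satisfies the same inequality with $-\bar v$. These vertices therefore lie in $\cU^+(z)$ and $\cU^-(z)$ respectively. The final block is within $O(L_j/M)$ of $z+(L_j-u)\bar v$, and $L_j-u\ge cL_j$, so it also lies in $\cU^+(z)$.

Finally, let $\xi$ be a vertex of the path preceding the chain. If $\xi\in\cR$, then $z-\xi\in\cK$ and $|z-\xi|>C_1w$, so $\xi\in\cU^-(z)$. Otherwise $\xi$ is within $\rho$ of $\beta(s)$ for some $s\le s_i$, and $u-s\ge w_{j+1}/3$. On $[s,u]$ we have $\tau\cdot\beta'\ge10\alpha$, except possibly on the intervals $[u_{2l'-1},u_{2l'}]$ with $l'<l$. These have total length $O(L_j/M)$, and they meet $[s,u]$ only if $u-s\ge cL_j$. Consequently,
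\[\tau\cdot(z-\xi)\ge\big(10\alpha-O(1/M)\big)(u-s),\qquad|z-\xi|\le\big(1+O(1/M)\big)(u-s).\]
For $M$ large this gives $\tau\cdot(z-\xi)\ge\alpha|z-\xi|$ and $|z-\xi|>C_1w$. So again $\xi\in\cU^-(z)$.

The distance requirements in $A(z,x)$ and $F(z,y)$ hold by the choice of $\rho'$. Thus both events occur, and the proof is complete.\qed

\section{Lower bounds on the chemical distance}\label{sec:distance}

\subsection{Proof of Theorem~\ref{thm:main}}
By monotonicity, we may take $p=p_c$. Let $f(k,T)$ be the probability that there is an open $k$-crossing that starts in $B(0,k)$ and has at most $Tk$ edges. Let $\delta$ and $C$ be as in Theorem~\ref{thm:straight}, with $C\ge2$ an integer.

\begin{lem}\label{lem:BK}
Let $k$ be large, and suppose that $f(k,T)\le k^{-1/4}$. For a vertex $x$ and $m\ge1$, consider the event that some open self-avoiding path from $x$ has at least $m$ $k$-pieces, and that at least $\delta m/4$ of the first $m$ have at most $Tk$ edges. This event has probability at most $e^{-m}$.
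\end{lem}

\begin{proof}
Round the starting points of the first $m$ pieces to the grid $\lfloor k/d\rfloor\Z^d$. There are at most $e^{O(m)}$ possibilities for the rounded sequence and for the set of indices of the short pieces. The pieces are edge-disjoint. By the BK inequality, each possibility has probability at most $k^{-\delta m/16}$.
\end{proof}

Take $k_0$ large, and set $k_{i+1}:=k_i^C$ and $T_i:=\frac12(1+\delta/2)^i$. We claim that
\begin{equation}\label{eq:induction}
f(k_i,T_i)\le k_i^{-1/4}\qquad\text{for all }i\ge0.
\end{equation}
For $i=0$ the left side vanishes. Assume the claim for $i$, and write $k=k_i$ and $K=k_{i+1}$.

A $K$-crossing $\gamma$ with at most $T_{i+1}K$ edges has at most $(1+\delta/2)K/k$ $k$-pieces with more than $T_ik$ edges. If $k\cN_k(\gamma)>(1+\delta)K$, then $\gamma$ is as in Lemma~\ref{lem:BK} with $T=T_i$ and $m=\lceil(1+\delta)K/k\rceil$. Together with Theorem~\ref{thm:straight}, this gives
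\[f(K,T_{i+1})\le K^{-1/3}+(2K+1)^de^{-K/k}\le K^{-1/4},\]
which proves \eqref{eq:induction}.

Given $T\ge2$, let $i$ be minimal such that $T_i\ge8T$, and set $k:=k_i$. Then $2k\le\exp(T^{C'})$ for some $C'=C'(d)$. A self-avoiding path from $0$ to distance $n$ has at least $m:=\lfloor n/(2k)\rfloor$ $k$-pieces. If $m\ge1$ and the path has at most $Tn$ edges, then at most $n/(8k)\le m/2$ of its pieces have more than $T_ik$ edges. By \eqref{eq:induction} and Lemma~\ref{lem:BK},
\[\P(\cD_n\le Tn)\le e^{-m}\le3e^{-n/(2k)},\]
and this is trivially true when $m=0$. The first assertion follows. The second is obtained with $T=(\frac12\log n)^{1/C'}$.\qed

\subsection{Proofs of Theorem~\ref{thm:mu} and Corollary~\ref{cor:fpp}}
Let $C$ be as in Theorem~\ref{thm:main}, and let $p>p_c$. Keeping each open edge of a $\P_p$-configuration with probability $p_c/p$ produces a critical configuration. A path with at most $Tn$ edges survives with probability at least $(p_c/p)^{Tn}$. Hence, for $T\ge2$,
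\begin{equation}\label{eq:above}
\P_p(\cD_n\le Tn)\le3\exp\Big(n\big(T\log(p/p_c)-e^{-T^C}\big)\Big).
\end{equation}

Take $T=(\frac12\log\frac1{p-p_c})^{1/C}$, so that $e^{-T^C}=\sqrt{p-p_c}$. For $p$ close to $p_c$, the right side of \eqref{eq:above} tends to zero as $n\to\infty$. On the other hand, $\P_p(0\leftrightarrow nx)$ is bounded below. Therefore $\mu_p(x)\ge T|x|$ for $x\in\Z^d$, and hence for $x\in\R^d$. For the remaining values of $p$, the bound $\mu_p(x)\ge|x|$ suffices. This proves Theorem~\ref{thm:mu}.

For the corollary, we may likewise assume that $H$ is large. A path of passage time at most $Tn$ has at most $Tn$ edges, and at most $Tn/H$ of them are closed. Open each closed edge independently with probability $1/H$. This produces a configuration with parameter $p\le p_c+1/H$, in which the path is open with probability at least $H^{-Tn/H}$. So the probability of reaching distance $n$ within time $Tn$ is at most $H^{Tn/H}\,\P_p(\cD_n\le Tn)$. By \eqref{eq:above}, this tends to zero for $T=(\frac12\log H)^{1/C}$.\qed

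\appendix
\section{Combinatorial lemmas}

\begin{proof}[Proof of Lemma~\ref{lem:maximal}]
This is the discrete Hardy--Littlewood inequality. Among the real intervals $[i,j]$ in question, take a minimal subfamily with the same union. No point lies in three of its members, so their total length is at most $2\lambda^{-1}\sum_la_l$. Each interval $[i,j]$ contains at most $2(j-i)$ integers.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:select}]
Write $\pi_{i,a}:=\P(G_{i,a}\mid\cF_i)$, $\pi:=\max_i\E[\max_a\pi_{i,a}]$ and $\varepsilon:=|\mathcal A|^{-1/m}$. By Markov's inequality, the probability that some $\pi_{i,a}$ exceeds $\varepsilon$ is at most $J\pi/\varepsilon$.

For fixed $a$ and $i_1<\dots<i_m$, conditioning successively on $\cF_{i_m},\dots,\cF_{i_2}$ gives
\[\P\Big(\bigcap_{l=1}^mG_{i_l,a}\cap\{\pi_{i_l,a}\le\varepsilon\}\Big)\le\varepsilon^{m-1}\pi.\]
The sum over $a$ and over the indices is at most $2^J|\mathcal A|\varepsilon^{m-1}\pi=2^J\pi/\varepsilon$.
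\end{proof}

\end{document}
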